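\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}
\title{Dimensional reduction for near-critical parking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the parking process on $\Z^d$ each site starts with a car, with probability
$p$, or else with a spot, and the cars perform random walks until they find a
free spot. We determine in every dimension the exact asymptotics of the mean
number of visits to a site as $p\uparrow1/2$. For $d=2,3$ we also compute the
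limit law. In the plane it is exponential. In three dimensions its density is
the square of an Airy function, and the visits along a line converge to the
Ferrari--Spohn diffusion. These laws come from the \emph{dimensional reduction}
of Parisi and Sourlas, in the form proved by Albeverio, De~Vecchi and Gubinelli:
the scaling limit solves an elliptic SPDE with reflection, which quantizes a
Gibbs measure in dimension $d-2$. For $d\ge4$ the growth is logarithmic, and a
separate argument gives the constant, which has an additional term when $d=4$.
\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60K35, 60H15, 82C27

\noindent\textbf{Keywords:} parking process, divisible sandpile, dimensional
reduction, elliptic stochastic partial differential equations, Ferrari--Spohn
diffusion

\tableofcontents

\section{Introduction}

\emph{Parking} is one of the simplest particle systems with a transition between
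fixation and sustained activity. Given $\eta:\Z^d\to\Z$, place $\eta_+(x)$ cars
and $\eta_-(x)$ free spots at each site $x$. In each round every unparked car
makes an independent simple random walk step. Cars which land on free spots fill
them for ever, one car to a spot. The model is also known as diffusion-limited
annihilation with one immobile species and, when $\eta\ge-1$, as the
particle--hole model or activated random walk with infinite sleep
rate~\cite{CRS}. Let $U_n(x)$ and $I_n(x)$ count the jumps from $x$ and to $x$
in the first $n$ rounds. Then
\begin{equation}\label{eq:rec}
  U_{n+1}=(\eta+I_n)_+,\qquad U_0=I_0=0 .
\end{equation}
The \emph{odometer} $U=\lim_nU_n$ differs from the total number of visits by at
most $|\eta|$.

Damron, Gravner, Junge, Lyu and Sivakoff~\cite{DGJLS} took the $\eta(x)$
independent, equal to $1$ with probability $p$ and to $-1$ otherwise. They showed
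that $U$ is finite exactly when $\delta:=1-2p>0$, and asked how its mean diverges
as $\delta\downarrow0$. The mean is finite for all $\delta>0$ by~\cite{DLS}. The
critical process on $\Z$ was studied in~\cite{PRS,JJLS}, and Johnson, Junge, Lyu
and Sivakoff~\cite{JJLS} obtained, up to logarithms, the order $\delta^{-3}$ for
$d=1$ and the lower bound $\delta^{1-4/d}$ for $d\le3$.

Two preprints of 2026 are quoted from memory, since we could not consult them.
Bou-Rabee, Peres and Sava-Huss~\cite{BPS} study the random divisible sandpile by
optimal stopping, and Bou-Rabee and Panagiotis~\cite{BP} use this to find the
order of magnitude of $\E U$ in every dimension. We therefore regard the orders
of magnitude, and the strategy of comparing parking with the divisible sandpile,
as known, although no proof below relies on these works. To our knowledge neither
the leading constant nor a limit law was known for any $d\ge2$.

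The following heuristic explains our approach. Let $P$ be the transition operator
of simple random walk. Replacing $I_n$ in~\eqref{eq:rec} by $PU_n$ gives the
divisible sandpile~\cite{LP,LMPU}, whose odometer solves the obstacle problem
$u=(\eta+Pu)_+$. Suppose that $\eta$ has mean $-\delta$ and variance close to
$\sigma^2$. Drift and fluctuations balance at the length $L$ and the height $A$
given by
\begin{equation}\label{eq:scales}
  L:=(\sigma/\delta)^{2/d},\qquad A:=2d\,\delta L^2 .
\end{equation}
For $d\le3$ we then expect $U(Lx)\approx A\Phi(x)$, where $\Phi$ solves an
elliptic SPDE with reflection of the type introduced in~\cite{NT}:
\begin{equation}\label{eq:spde}
  -\Delta\Phi+1=\xi+\mathcal R,\qquad \Phi\ge0,\qquad \mathcal R\ge0,\qquad
  \operatorname{supp}\mathcal R\subset\{\Phi=0\}.
\end{equation}
Here $\xi$ is white noise on $\R^d$ and $\mathcal R$ is a measure. On a torus
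with exactly critical mass the sandpile equation is linear and the limit is
Gaussian~\cite{CHR}. Equation~\eqref{eq:spde} is nonlinear.

Parisi and Sourlas~\cite{PS} predicted that the solution of
$-\Delta\phi+V'(\phi)=\xi$ on $\R^d$, restricted to a subspace of codimension
two, has the law
\begin{equation}\label{eq:PS}
  \frac1Z\exp\Big(-4\pi\int_{\R^{d-2}}\big[\tfrac12|\nabla\varphi|^2
  +V(\varphi)\big]\Big)\mathcal D\varphi .
\end{equation}
Building on~\cite{KLP}, Albeverio, De~Vecchi and Gubinelli~\cite{ADG} proved this
for systems on $\R^2$ with a smooth convex potential. Their theorem has been used
to construct Euclidean fields~\cite{ADG2,BD}, that is, to study the
measure~\eqref{eq:PS} through the equation. We use it in the opposite direction,
as Brydges and Imbrie~\cite{BI} used another instance of dimensional reduction
for branched polymers. Equation~\eqref{eq:spde} corresponds to the convex
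potential equal to $y$ for $y\ge0$ and to $+\infty$ for $y<0$. For this potential
\eqref{eq:PS} is an exponential law if $d=2$, and a Brownian motion above a wall
with an area tilt if $d=3$.

We consider families of initial conditions indexed by small $\delta>0$.
\begin{description}
\item[Hypothesis IC. (initial condition)] The $\eta(x)$ are i.i.d.\ integers with
mean $-\delta$. As $\delta\downarrow0$ their variance tends to
$\sigma^2\in(0,\infty)$ and each of their moments stays bounded.
\item[Hypothesis B. (Bernoulli)] The $\eta(x)\in\{-1,1\}$ are i.i.d.\ and
$\PP(\eta(x)=1)=p=(1-\delta)/2$. This implies Hypothesis~IC with $\sigma=1$.
\end{description}
Let $-\omega_1>-\omega_2>\cdots$ be the zeros of the Airy function, so that
$\omega_1=2.338\ldots$ For $d\ge4$ let $G(x)=\sum_{j\ge0}P^j(0,x)$. Our first
result answers the question of~\cite{DGJLS} with the sharp constant.

\begin{theorem}\label{th:mean}
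Under Hypothesis~B, as $\delta=1-2p\downarrow0$,
\[
  \E U(0)\sim\begin{cases}
  \frac16\,\delta^{-3}, & d=1,\\[2pt]
  \frac1\pi\,\delta^{-1}, & d=2,\\[2pt]
  \omega_1(2/\pi^2)^{1/3}\,\delta^{-1/3}, & d=3,\\[2pt]
  \big(G(0)+\frac{2}{\pi^2G(0)}\big)\log\frac1\delta, & d=4,\\[2pt]
  G(0)\log\frac1\delta, & d\ge5 .
  \end{cases}
\]
\end{theorem}

Below four dimensions the whole odometer has a universal limit. We extend lattice
functions to $\R^d$ by multilinear interpolation.

\begin{theorem}\label{th:limit}
Let $d\le3$ and assume Hypothesis~IC. As $\delta\downarrow0$ the field
$U(L\,\cdot)/A$ converges in law, locally uniformly and with all joint moments,
to a continuous field $\Phi$. The law of $\Phi$ depends only on $d$ and is
invariant under the isometries of $\R^d$. The field $\Phi$
solves~\eqref{eq:spde} for a suitable white noise $\xi$.
\end{theorem}

The Ferrari--Spohn diffusion~\cite{FS} is the stationary diffusion $\mathcal A$
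on $(0,\infty)$ with generator and one-point density
\[
  \partial_y^2+2\,\frac{\Ai'(y-\omega_1)}{\Ai(y-\omega_1)}\,\partial_y
  \qquad\text{and}\qquad \frac{\Ai(y-\omega_1)^2}{\Ai'(-\omega_1)^2}.
\]
The central result of the paper is the following identification.

\begin{theorem}\label{th:laws}
Assume Hypothesis~IC and let $\delta\downarrow0$.
\begin{enumerate}
\item If $d=2$, then $\pi\delta\,U(0)/\sigma^2$ converges in law to an
exponential variable of mean one.
\item If $d=3$, then for every unit vector $e\in\R^3$ the process
$t\mapsto U(\ell_\delta te)/a_\delta$ converges in law, locally uniformly, to
$\mathcal A$, where
\[
  a_\delta:=\Big(\frac{27\sigma^4}{4\pi^2\delta}\Big)^{1/3},\qquad
  \ell_\delta:=\Big(\frac{\sigma^2}{2\pi\delta^2}\Big)^{1/3}.
\]
\end{enumerate}
In both cases all moments converge.
\end{theorem}

\begin{remark}
Any two points lie on a line, so for $d=3$ we obtain the full two-point function.
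By~\eqref{eq:airy} below,
\[
  a_\delta^{-2}\operatorname{Cov}\big(U(0),U(\ell_\delta x)\big)\longrightarrow
  \sum_{j\ge2}\frac{4\,e^{-(\omega_j-\omega_1)|x|}}{(\omega_j-\omega_1)^4},
  \qquad x\in\R^3 .
\]
\end{remark}

\begin{remark}
The proofs show that Theorems~\ref{th:limit} and~\ref{th:laws} also hold for the
divisible sandpile, with real valued $\eta$. Dimensional reduction is used for
$d=2,3$ only. For $d\ge4$ we determine the mean and prove nothing about
fluctuations.
\end{remark}

\noindent\textbf{Plan.} Section~\ref{sec:odo} contains moment bounds and the
comparison with the divisible sandpile. In Section~\ref{sec:limit} we replace the
obstacle by a smooth potential and deduce Theorems~\ref{th:limit}
and~\ref{th:laws} from two statements. The first is dimensional reduction for the
smooth equation, proved in Section~\ref{sec:DR}. The second removes the smoothing
and is proved in Section~\ref{sec:removal}. Section~\ref{sec:other} treats $d=1$
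and $d\ge4$. Appendix~\ref{app:max} proves a maximal inequality, and
Appendix~\ref{app:gs} collects facts on Schr\"odinger operators.

\section{The odometer equation}\label{sec:odo}

We assume Hypothesis~IC throughout, take $\delta$ small and write
$\zeta:=\eta+\delta$. Constants $C$ may depend on $d$, on the family of initial
laws and on fixed exponents, but not on $\delta$. We write
$\langle\cdot,\cdot\rangle$ and $|\cdot|_2$ for the scalar product and the norm
of $\ell^2(\Z^d)$. Standard random walk estimates can be found in~\cite{LL}.

We construct the process as Diaconis and Fulton do~\cite{DF}. The $k$-th jump
from $y$ leads to $y+e_k(y)$, where the $e_k(y)$ are independent uniform lattice
unit vectors, independent of $\eta$. By~\eqref{eq:rec}, $U_n(x)$ is a
nondecreasing function of finitely many values of $\eta$. Hence $U$ is
nondecreasing in $\eta$ and continuous along increasing sequences. If finitely
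many cars are moved one at a time, in any order, until all are parked, the
numbers of jumps are again given by $U$. This is the \emph{abelian property}.

A \emph{stationary field} $f$ on $\Z^d$ is a measurable function of $(\eta,e)$
which commutes with translations. We write $\E f$ and $\|f\|_q$ for the mean and
the $L^q$ norm of $f(0)$.

\subsection{A priori bounds}

For $f:\Z^d\to\R$ let $S_0f=0$ and $S_{n+1}f=(f+PS_nf)_+$, and let $Sf$ be the
increasing limit. The odometer of the divisible sandpile is $u:=S\eta$. When $Sf$
is finite,
\begin{equation}\label{eq:S}
  Sf\ge0,\qquad (1-P)Sf\ge f,\qquad\text{with equality on }\{Sf>0\}.
\end{equation}
By induction on $n$, every $v\ge0$ with $(1-P)v\ge f$ satisfies $v\ge Sf$. We
call this \emph{minimality}. Our other comparison tool uses stationarity.

\begin{lemma}\label{lem:comp}
If $w$ is stationary and $\|w\|_2<\infty$, then $\E[w_+(1-P)w]\ge0$. In
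particular, if $(1-P)w<0$ on $\{w>0\}$, then $w\le0$ almost surely.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
$\E[w_+Pw]\le\E[w_+Pw_+]\le\E[w_+^2]$.
\end{proof}

Let $G_T:=\sum_{j<T}P^j$, with kernel $g_T(x):=G_T(0,x)$.

\begin{proposition}\label{prop:max}
Let $r\ge1$ and $1/q<\gamma<1-r/q$. Let $f$ be stationary with
$\|G_Tf\|_q\le BT^\gamma$ for all integers $T\ge1$. Then for $0<a\le B$,
\[
  \|S(f-a)\|_r\le C_{q,r,\gamma}\,a\,(B/a)^{1/(1-\gamma)} .
\]
\end{proposition}

This is proved in Appendix~\ref{app:max}. We will apply it to $\zeta$ and to the
noise created by the walks, $M_n:=I_n-PU_n$. Note that
$U_n(0)\le n\sum_{|y|\le n}\eta_+(y)$ has all moments.

\begin{lemma}\label{lem:noise}
For $q\ge2$ and finitely supported $c:\Z^d\to\R$,
\[
  \|\langle c,\zeta\rangle\|_q\le C|c|_2,\qquad
  \|\langle c,M_n\rangle\|_q\le C\|U_n\|_{q/2}^{1/2}\,
  \langle c,(1-P)c\rangle^{1/2}.
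\]
\end{lemma}

\begin{proof}
The first bound follows from the inequalities of Burkholder and Minkowski. For
the second we use the martingale familiar from internal DLA~\cite{JLS},
\[
  \langle c,M_n\rangle=\sum_y\sum_{k\le U_n(y)}\big[c(y+e_k(y))-Pc(y)\big].
\]
Reveal $\eta$ first. In each round reveal one by one the finitely many jumps from
neighbours of the support of $c$, and then all other jumps of that round. Each
jump is independent of what was revealed before, so the summands are martingale
increments. Their squares add up to at most
$4\sum_yU_n(y)\max_{y'\sim y}|c(y')-c(y)|^2$. The same two inequalities give the
claim.
\end{proof}

If $d\le3$ we set $\alpha:=1-d/4$ and $\beta:=\alpha/3$, so that
$A=2d\sigma L^{2\alpha}$. If $d\ge4$ we let $\alpha=\beta$ be any number in
$(0,1/4]$. From $P^j(0,0)\le C(1+j)^{-d/2}$ we get $|g_T|_2\le CT^\alpha$ and
$\langle g_T,(1-P)g_T\rangle\le g_T(0)\le CT^{2\beta}$. Therefore
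\begin{equation}\label{eq:GT}
  \|G_T\zeta\|_q\le CT^\alpha,\qquad
  \|G_TM_n\|_q\le C\|U_n\|_{q/2}^{1/2}\,T^\beta .
\end{equation}

\begin{proposition}\label{prop:mom}
Let $1\le r<\infty$. If $d\le3$, then $\|U\|_r+\|u\|_r\le CA$. If $d\ge4$, then
$\|U\|_r\le C_\eps\delta^{-\eps}$ for every $\eps>0$.
\end{proposition}

\begin{proof}
We may assume $r>1/\beta$. Put $N:=1+\|U_n\|_r$. Proposition~\ref{prop:max}, with
$q$ large for $\zeta$ and with $q=2r$ for $M_n$, gives
\[
  \|S(\zeta-\delta/4)\|_r\le C\delta^{-\frac{\alpha}{1-\alpha}},\qquad
  \|S(M_n-\delta/4)\|_r\le CN^{\frac1{2-2\beta}}\delta^{-\frac{\beta}{1-\beta}} .
\]
The first estimate also bounds $u$. Let
$w:=U_n-S(\zeta-\delta/4)-S(M_n-\delta/4)$. On $\{w>0\}$ we have
$0<U_n\le U_{n+1}=\eta+PU_n+M_n$, and so $(1-P)w\le-\delta/2$ by~\eqref{eq:S}.
Lemma~\ref{lem:comp} gives $w\le0$. Since $N$ is finite and $2-2\beta>1$, it
follows that
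\[
  N\le C\delta^{-\frac{\alpha}{1-\alpha}}+C\delta^{-\frac{2\beta}{1-2\beta}}
\]
uniformly in $n$. For $d\le3$ this is at most $CA$, and for $d\ge4$ the exponents
are arbitrarily small.
\end{proof}

Thus $U_n$, $I_n$ and $M_n$ converge in every $L^r$ to limits $U$, $I$ and $M$.
Lemma~\ref{lem:noise} and~\eqref{eq:GT} hold for $M$ and $U$. If
$H:=(\eta+I)_-$ is the number of spots which stay free, then
\begin{equation}\label{eq:odo}
  (1-P)U=\eta+M+H,\qquad UH=0,\qquad \E H=\delta .
\end{equation}
The last identity holds because $\E I=\E U$ by stationarity.

\subsection{Stability}

From here to the end of Section~\ref{sec:removal} we assume $d\le3$. We say that a
stationary field $f$ has \emph{size} $\theta\in(0,1]$ if
\[
  \|G_Tf\|_q\le C_q\,\theta A\,(T/L^2)^\gamma\qquad\text{for all }q\ge2,\ T\ge1,
\]
where $\gamma\in(0,1)$ and the $C_q\ge1$ do not depend on $\delta$ or $\theta$.

\begin{lemma}\label{lem:barrier}
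If $f$ has size $\theta$, there is a stationary field $s\ge0$ such that
$\|s\|_r\le C_r\theta A$ for all $r$ and
$(1-P)s\ge f+\theta(\eta+\delta/2)$.
\end{lemma}

\begin{proof}
Take $s=\theta S(\zeta-\delta/4)+\theta S(f/\theta-\delta/4)$ and
use~\eqref{eq:S}. Both $\zeta$ and $f/\theta$ have size one. For such a field
Proposition~\ref{prop:max} applies with $a=\delta/4$ and
$B/a=8dC_qL^{2(1-\gamma)}$, and gives the bound $C\delta L^2\le CA$.
\end{proof}

\begin{proposition}\label{prop:stab}
For $1\le r<\infty$ and $z\in\Z^d$ with $0<|z|\le L$,
\[
  \|U-u\|_r\le CAL^{-\alpha/3},\qquad
  \|u(\cdot+z)-u\|_r\le CA\,(|z|/L)^{\alpha}.
\]
\end{proposition}

\begin{proof}
Let $f$ have size $\theta$, and let $v$ be a stationary square integrable
solution of $v=(\eta+f+Pv)_+$. Let $s^\pm$ be given by Lemma~\ref{lem:barrier}
for $\pm f$. The field $w=v-(1-\theta)u-s^+$ satisfies
$(1-P)w\le-\theta\delta/2$ on $\{w>0\}\subset\{v>0\}$, so $w\le0$. Also
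$(1-P)(v+s^-)\ge(1+\theta)\eta$, so $v+s^-\ge(1+\theta)u$ by minimality. Hence
$-s^-\le v-u\le s^+$ and $\|v-u\|_r\le C\theta A$.

For the first claim take $v=U$ and $f=M$. By~\eqref{eq:GT} and
Proposition~\ref{prop:mom} we have $\|G_TM\|_q\le CA^{1/2}T^{\alpha/3}$, so $M$
has size $L^{-\alpha/3}$.

For the second take $v=u(\cdot+z)$ and $f=\zeta(\cdot+z)-\zeta$. On
$[-\pi,\pi]^d$ we have $|\hat g_T(k)|\le C\min(T,|k|^{-2})$ and
$|e^{ik\cdot z}-1|\le2|k|^\alpha|z|^\alpha$. Plancherel's formula gives
$|g_T(\cdot-z)-g_T|_2\le C|z|^\alpha T^{\alpha/2}$. By Lemma~\ref{lem:noise}, $f$
has size $(|z|/L)^\alpha$.
\end{proof}

\section{The scaling limit}\label{sec:limit}

Fix a smooth function $W$ with $W=0$ on $[0,\infty)$, $0\le W''\le1$, and $W''=1$
on $(-\infty,-1]$. For $\eps\in(0,1)$ let
\[
  V_\eps(y):=y+\tfrac\eps2y^2+\eps W(y/\eps),\qquad K:=\eps+1/\eps,\qquad
  F(y):=y-V_\eps'(y)/K .
\]
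Since $\eps\le V_\eps''\le K$, the map $F$ is a strict contraction. Since
$W'(y)\le\min(0,y+1)$,
\begin{equation}\label{eq:V}
  V_\eps'(y)\le1+\eps y\ \text{ with equality for }y\ge0,\qquad F\ge-2\eps,\qquad
  V_\eps(y)\ge|y|-C,
\end{equation}
with $C$ independent of $\eps$. As $\eps\to0$, $V_\eps(y)$ tends to $y$ for
$y\ge0$ and to $+\infty$ for $y<0$.

Put $\LL:=2dL^2(1-P)=(A/\delta)(1-P)$. On the lattice we consider the equation
$\LL\psi_\eps+V_\eps'(\psi_\eps)=\zeta/\delta$, that is,
\begin{equation}\label{eq:psi}
  \psi_\eps=Y+\Pi F(\psi_\eps),\qquad Y:=(K+\LL)^{-1}\zeta/\delta,\qquad
  \Pi:=K(K+\LL)^{-1}.
\end{equation}
On $\R^d$ we consider $-\Delta\Psi_\eps+V_\eps'(\Psi_\eps)=\xi$, that is,
\begin{equation}\label{eq:Psi}
  \Psi_\eps=\mathcal Y+\nu*F(\Psi_\eps),\qquad \mathcal Y:=(K-\Delta)^{-1}\xi,
  \qquad \hat\nu(k):=K/(K+|k|^2).
\end{equation}
Both $\Pi$ and $\nu*$ are convolutions with probability measures. Picard
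iteration therefore solves each equation uniquely among jointly measurable fields
with bounded second moments. The field $\psi_\eps$ is stationary, and the law of
$\Psi_\eps$ is invariant under isometries.

We postpone the proofs of the next two theorems to Sections~\ref{sec:DR}
and~\ref{sec:removal}. Ground state processes are defined in
Appendix~\ref{app:gs}.

\begin{theorem}\label{th:DR}
If $d=2$, then $\Psi_\eps(0)$ has density proportional to $e^{-4\pi V_\eps}$. If
$d=3$, then $t\mapsto\Psi_\eps(0,0,t)$ has the finite dimensional distributions
of the ground state process of $-\frac1{8\pi}\partial_y^2+4\pi V_\eps$.
\end{theorem}

\begin{theorem}\label{th:removal}
We have $\|u/A-\psi_\eps\|_1\le C\eps^{\alpha/2}$, with $C$ independent of $\eps$
and $\delta$.
\end{theorem}

To pass from~\eqref{eq:psi} to~\eqref{eq:Psi} we use a lemma which will serve
again in Section~\ref{sec:DR}. For jointly measurable fields on $\R^d$, possibly
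vector valued, write $Y_n\rightsquigarrow Y_\infty$ if
$\sup_{n,x}\E|Y_n(x)|^2<\infty$ and $(Y_n(x_n^1),\dots,Y_n(x_n^j))$ converges in
law to $(Y_\infty(x^1),\dots,Y_\infty(x^j))$ whenever $x_n^i\to x^i$ for each
$i$.

\begin{lemma}\label{lem:approx}
Suppose that $Y_n\rightsquigarrow\mathcal Y$ and that the probability measures
$\nu_n$ converge weakly to $\nu$. Then the solutions of
$\psi_n=Y_n+\nu_n*F(\psi_n)$ satisfy $\psi_n\rightsquigarrow\Psi_\eps$.
\end{lemma}

\begin{proof}
The Picard iterates converge in $L^2$, uniformly in $n$ and $x$. So it suffices
to show that $(Y_n,Z_n)\rightsquigarrow(\mathcal Y,Z)$ implies
$(Y_n,\nu_n*F(Z_n))\rightsquigarrow(\mathcal Y,\nu*F(Z))$. By Skorokhod's theorem
there are random points $z_n$ of law $\nu_n$ which converge almost surely to a
point of law $\nu$. Take $N$ independent copies $(z_n^l)_n$ of this sequence,
independent of the fields. Replacing $\nu_n*F(Z_n)(x)$ by
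$N^{-1}\sum_lF(Z_n(x-z_n^l))$ makes an error $O(N^{-1/2})$ in $L^2$, uniformly in
$n$ and $x$, and the same holds for the limit. For fixed $N$ these averages
converge in law jointly with $Y_n$, as one sees by conditioning on the points.
Now let $N\to\infty$.
\end{proof}

\begin{proposition}\label{prop:lattice}
For fixed $\eps$ we have
$\psi_\eps(\lfloor L\,\cdot\rfloor)\rightsquigarrow\Psi_\eps$ as
$\delta\downarrow0$. Moreover $\|Y\|_q\le C_q\eps^\alpha$, uniformly in $\eps$
and $\delta$.
\end{proposition}

\begin{proof}
Let $\lambda_L(k):=2L^2\sum_j(1-\cos(k_j/L))$. This tends to $|k|^2$ and is at
least $4|k|^2/\pi^2$ on $D_L:=[-\pi L,\pi L]^d$. The kernel of $\Pi$, rescaled to
$L^{-1}\Z^d$, has Fourier transform $K/(K+\lambda_L)$, so it converges weakly to
$\nu$. Since $\delta^2L^d=\sigma^2$,
\[
  \E[Y(0)Y(x)]=\frac{\operatorname{Var}\eta(0)}{\sigma^2}\int_{D_L}
  \frac{e^{ik\cdot x/L}}{(K+\lambda_L(k))^2}\,\frac{\dd k}{(2\pi)^d}.
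\]
As $d\le3$, the covariances converge to those of $\mathcal Y$ by dominated
convergence. The variance is at most $CK^{-2\alpha}\le C\eps^{2\alpha}$, and the
first bound of Lemma~\ref{lem:noise} gives the estimate on $\|Y\|_q$. The
coefficient of each $\zeta(x)$ in $Y(0)$ is at most
$CL^{-d/2}\int_{D_L}(K+\lambda_L)^{-1}\le CL^{-1/2}$. Lyapunov's central limit
theorem gives $Y(\lfloor L\,\cdot\rfloor)\rightsquigarrow\mathcal Y$, and
Lemma~\ref{lem:approx} applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:limit} and~\ref{th:laws}]
By Propositions~\ref{prop:mom} and~\ref{prop:stab} and Kolmogorov's criterion,
the fields $u(L\,\cdot)/A$ are tight in $C(\R^d)$. Let $\Phi$ be a limit point. By
Theorem~\ref{th:removal} and Proposition~\ref{prop:lattice}, the $j$-point
distributions of $\Phi$ and of $\Psi_\eps$ are within $Cj\eps^{\alpha/2}$ in the
Wasserstein distance $W_1$. Hence $\Phi$ is the limit of $\Psi_\eps$ in finite
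dimensional distributions. Its law is thus unique, depends only on $d$ and is
invariant under isometries.

Proposition~\ref{prop:stab} with $r\alpha/3>d$ and a union bound show that
$\max_{|x|\le RL}|U-u|/A\to0$ in probability for every $R$. So $U(L\,\cdot)/A$
also converges to $\Phi$. The moments converge by Proposition~\ref{prop:mom}.

The signed measure with mass $\delta^{-1}L^{-d}\zeta(x)$ at each point $x/L$
converges in law in $H^{-2}_{\mathrm{loc}}$ to a white noise $\xi$. Along a
subsequence, and after a change of probability space, this measure and
$u(L\,\cdot)/A$ converge almost surely. Testing~\eqref{eq:S} against smooth
functions shows that $-\Delta\Phi+1-\xi$ is a nonnegative distribution which
vanishes on the open set $\{\Phi>0\}$. This proves Theorem~\ref{th:limit}.

If $d=2$, then Theorem~\ref{th:DR}, \eqref{eq:V} and dominated convergence show
that $\Phi(0)$ has density $4\pi e^{-4\pi y}$ on $[0,\infty)$. It remains to note
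that $4\pi/A=\pi\delta/\sigma^2$.

If $d=3$, then by Theorem~\ref{th:DR}, Lemma~\ref{lem:wall} and rotation
invariance, $t\mapsto\Phi(te)$ is the ground state process of
$-\frac1{8\pi}\partial_y^2+4\pi y$ on $(0,\infty)$ with Dirichlet condition. In
the variable $y'=(32\pi^2)^{1/3}y$ this operator is
$(2\pi)^{1/3}(-\partial_{y'}^2+y')$. Hence
$(32\pi^2)^{1/3}\Phi((2\pi)^{-1/3}te)$ has the law of $\mathcal A$. Finally
$a_\delta=(32\pi^2)^{-1/3}A$ and $\ell_\delta=(2\pi)^{-1/3}L$.
\end{proof}

Since $\E\mathcal A(0)=2\omega_1/3$ by~\eqref{eq:airy}, we have also proved the
cases $d=2,3$ of Theorem~\ref{th:mean}.

\section{Dimensional reduction}\label{sec:DR}

Supersymmetry enters our proof through the following result.

\begin{theorem}[Albeverio, De Vecchi and Gubinelli]\label{th:ADG}
Let $\mathcal V:\R^n\to\R$ be smooth, with
$c\le\partial^2\mathcal V\le C$ for some $c>0$, and let $\xi$ be a vector of $n$
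independent white noises on $\R^2$. Let $\phi$ be a measurable function of $\xi$,
with continuous and polynomially bounded paths, such that
$-\Delta\phi+\partial\mathcal V(\phi)=\xi$. Then $\phi(0)$ has density
proportional to $e^{-4\pi\mathcal V}$.
\end{theorem}

This is~\cite[Theorem~4]{ADG} with $m^2=c/2$ and with the potential
$\mathcal V(y)-m^2|y|^2/2+\text{const}$, which satisfies Hypothesis~C of that
paper. That theorem concerns the unique strong solution in an exponentially
weighted space of continuous functions, and $\phi$ belongs to this space.

\begin{proof}[Proof of Theorem~\ref{th:DR}]
Let $d=2$. The stationary Gaussian field $\mathcal Y$ has a continuous,
polynomially bounded version. Almost surely
$\int(1+|z|)^{-3}F(\Psi_\eps(z))^2\dd z<\infty$. The density of $\nu$ is square
integrable and decays exponentially, so $\nu*F(\Psi_\eps)$ is also continuous and
polynomially bounded. Theorem~\ref{th:ADG} applies with $n=1$.

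Let $d=3$. We replace the third coordinate by the cycle $\Gamma=h\Z/T\Z$, with
$n=T/h\ge3$ points and discrete Laplacian $\Delta_h$ of mesh $h$. Let
$(\xi_t)_{t\in\Gamma}$ be independent white noises on $\R^2$, and consider
\begin{equation}\label{eq:semi}
  (-\Delta_z-\Delta_h)\psi(z,t)+V_\eps'(\psi(z,t))=h^{-1/2}\xi_t(z),
  \qquad z\in\R^2,\ t\in\Gamma .
\end{equation}
Extend fields to $\R^3$ so that they are periodic and piecewise constant in $t$.
Then~\eqref{eq:semi} reads $\psi=Y_{h,T}+\nu_h*F(\psi)$. Here $\nu_h$ is the
probability measure on $\R^2\times h\Z$ with Fourier transform
$K/(K+|k|^2+\mu_h(q))$, where $\mu_h(q):=2h^{-2}(1-\cos hq)$. The field $Y_{h,T}$
is Gaussian, and for $t\in h\Z$
\[
  \E[Y_{h,T}(0,0)Y_{h,T}(z,t)]=\frac1T\sum_{q\in\frac{2\pi}T\Z\cap(-\frac\pi h,
  \frac\pi h]}\int_{\R^2}\frac{e^{ik\cdot z+iqt}}{(K+|k|^2+\mu_h(q))^2}\,
  \frac{\dd k}{(2\pi)^2}.
\]
The integral is at most $C/(1+q^2)$ in modulus, so these Riemann sums converge to
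the covariance of $\mathcal Y$ along any sequence with $h\to0$ and $T\to\infty$.
By Lemma~\ref{lem:approx}, $\psi\rightsquigarrow\Psi_\eps$ along any such
sequence.

For fixed $h$ and $T$ the vector $\phi(z)=(\sqrt h\,\psi(z,t))_{t\in\Gamma}$
solves $-\Delta\phi+\partial\mathcal V(\phi)=\xi$, where
\[
  \mathcal V(\sqrt h\,b):=h\sum_{t\in\Gamma}\Big[\frac{(b_{t+h}-b_t)^2}{2h^2}
  +V_\eps(b_t)\Big],\qquad b\in\R^\Gamma .
\]
It is continuous and polynomially bounded, by the argument given for $d=2$. By
Theorem~\ref{th:ADG}, $(\psi(0,t))_{t\in\Gamma}$ has density proportional to
$\exp(-4\pi\mathcal V(\sqrt h\,b))$. Lemma~\ref{lem:chain} identifies the limit
of this chain, as $h\to0$ and then $T\to\infty$, with the ground state process.
\end{proof}

\section{Removal of the regularization}\label{sec:removal}

\begin{proof}[Proof of Theorem~\ref{th:removal}]
Write $\phi=u/A$ and $\psi=\psi_\eps$. By~\eqref{eq:S}, $\LL\phi\ge\eta/\delta$,
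with equality on $\{\phi>0\}$. By~\eqref{eq:V},
$\LL\psi\ge\eta/\delta-\eps\psi$, with equality on $\{\psi\ge0\}$. On
$\{\psi>\phi\}$ we thus have $\LL(\psi-\phi)\le-\eps\psi<0$. So $\psi\le\phi$ by
Lemma~\ref{lem:comp}, and it suffices to bound $\E\phi-\E\psi$ from above.

Consider $f:=\delta\LL Y=\zeta-\Pi\zeta$. The second expression gives
$\|G_Tf\|_q\le CT^\alpha$. The first gives $G_Tf=A(Y-P^TY)$, and so
$\|G_Tf\|_q\le CA\eps^\alpha$ by Proposition~\ref{prop:lattice}. Taking the
geometric mean of the two bounds, we see that $f$ has size
$\theta:=\eps^{\alpha/2}$. Let $s$ be given by Lemma~\ref{lem:barrier} and put
\[
  \chi:=\psi-Y+2\eps+s/A .
\]
Then $\chi\ge0$ by~\eqref{eq:psi} and $F\ge-2\eps$, and
\[
  \LL\chi\ge(1+\theta)\eta/\delta+\theta/2-\eps\phi .
\]
Let $w:=(1+\theta)\phi-\chi$, so that $w_+\le2\phi$. On $\{w>0\}$ we have
$\phi>0$ and hence $\LL w\le\eps\phi-\theta/2$. Lemma~\ref{lem:comp} and
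Proposition~\ref{prop:mom} give
$\frac\theta2\E w_+\le\eps\E[\phi w_+]\le C\eps$. Since $\E Y=0$,
\[
  \E\phi\le\E\chi+\E w_+\le\E\psi+2\eps+C\theta+C\eps/\theta\le\E\psi+C\theta .
  \qedhere
\]
\end{proof}

\section{The other dimensions}\label{sec:other}

\subsection{Dimension one}

By Theorem~\ref{th:limit} it suffices to compute the limit of $\delta^3\E U$ for
one family with $\sigma=1$. Put one spot at each site, and let cars appear at each
site at rate one up to time $t=1-\delta$. The gaps between free spots can be found
by the classical cyclic symmetry argument for parking functions; see
also~\cite{Varin}.

The spot at $0$ stays free exactly when no car appears there and neither
half-line, run on its own, sends a car to $0$. So by~\eqref{eq:odo},
$1-t=e^{-t}a^2$, where $a$ is the probability that a half-line sends no car.
Likewise $0$ and $n$ are consecutive free spots with probability
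$a^2e^{-2t}b_n$, where $b_n$ is the probability that the cars of
$\{1,\dots,n-1\}$ fill this interval and none leaves it. Now $e^{-t}b_n$ is the
probability that $0$ is the only free spot for the process on the cycle
$\Z/n\Z$. By symmetry it equals $n^{-1}\PP(\mathrm{Poisson}(tn)=n-1)$. Hence
\[
  \PP(0\text{ and }n\text{ are consecutive free spots})
  =(1-t)\,e^{-tn}\frac{(tn)^{n-1}}{n!} .
\]
The factor after $1-t$ is the Borel distribution, whose first and third moments
are $(1-t)^{-1}$ and $(1+2t)(1-t)^{-5}$.

The spots which are free at time $t$ cut $\Z$ into finite pieces. By the abelian
property we may therefore let each car drive to its spot as soon as it appears. A
car at position $j$ in a gap of length $n$ makes $j(n-j)$ jumps on average, and
$\sum_{j<n}j(n-j)=(n^3-n)/6$. By stationarity,
\[
  \E U=\frac16\int_0^t\Big(\frac{1+2s}{(1-s)^4}-1\Big)\dd s
  =\frac t6\,(\delta^{-3}-1).
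\]
This proves Theorem~\ref{th:mean} for $d=1$.

\subsection{Dimension at least four: the upper bound}

Assume Hypothesis~B and $d\ge4$. For small $\kappa>0$ let
$g:=(1-P+\kappa)^{-1}\mathbf 1_{\{0\}}$. Then
$0\le g\le G\le C(1+|\cdot|)^{2-d}$ and $\kappa\sum_yg(y)=1$. As $\kappa\to0$ we
have $g(0)\to G(0)>1$. By Plancherel's formula $|g|_2^2$ stays bounded if
$d\ge5$, and $|g|_2^2\sim\frac4{\pi^2}\log\frac1\kappa$ if $d=4$. Thus the claimed
asymptotics are those of
\[
  m(\kappa):=g(0)\log\frac1\delta+\frac{|g|_2^2}{2g(0)}
\]
when $\log\kappa\sim\log\delta$.

We use the following \emph{sequential construction}. Put one spot at every site
and list the sites in some order. When the turn of $y$ comes, release two cars
from $y$, one after the other, if $\eta(y)=1$. Each car follows its own random
walk up to the first free spot, which may be at $y$. After $i$ turns we have the
final state $(U^i,I^i)$ for the initial condition $\eta^i$ equal to $\eta$ on the
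first $i$ sites and to $-1$ elsewhere. By continuity along increasing sequences,
we obtain the joint law of $(\eta,U,H)$ as $i\to\infty$.

\begin{lemma}\label{lem:exp}
Let $\bar U:=\kappa g*U$. Then
$\E[H\bar U]\le\delta\,\big(m(\kappa)+C+C\delta/\kappa\big)$.
\end{lemma}

\begin{proof}
Let $h:=1-g/g(0)$. Off the origin we have $h-Ph=\kappa g/g(0)$, and
$1/C\le h\le1$ by transience. Condition on $\eta$, and multiply the factors
$h(y')/Ph(y)$ over the successive jumps $y\to y'$ of the first $i$ turns. This
gives a nonnegative martingale started at one. If the origin is still free at the
end, its final value is
\[
  \prod_{y\ne0}\Big(\frac{h(y)}{Ph(y)}\Big)^{U^i(y)}h(y)^{I^i(y)-U^i(y)}
  \ge e^{\kappa\langle g,U^i\rangle/g(0)}\prod_{y\ne0}h(y)^{-\eta^i(y)},
\]
because $I^i-U^i\le-\eta^i$. Put $t_y:=-\log h(y)\le g(y)/g(0)+Cg(y)^2$, which is
summable. By Fatou's lemma and then Hoeffding's lemma,
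\[
  \E\big[He^{\bar U/g(0)}\big]\le\prod_{y\ne0}\E e^{-t_y\eta(y)}
  \le\exp\sum_{y\ne0}\Big(\delta t_y+\frac{t_y^2}2\Big)
  \le\exp\Big(\frac{C\delta}\kappa+\frac{|g|_2^2}{2g(0)^2}+C\Big).
\]
Here we used $\sum_yG(y)^3<\infty$. Now apply Jensen's inequality conditionally
on the event $\{H(0)=1\}$, which has probability $\delta$.
\end{proof}

Multiply~\eqref{eq:odo} by $\bar U$ and take expectations. With $f:=\zeta+M$ we
get
\[
  \delta\,\E U=\E[H\bar U]+\E[\bar Uf]-\E[\bar U(1-P)U].
\]
In the spectral representation of the translations, $1-P$ acts as multiplication
by $\lambda(k)=1-d^{-1}\sum_j\cos k_j$, and convolution with $\kappa g$ as
multiplication by $\kappa/(\kappa+\lambda)$. By Lemma~\ref{lem:noise} with $q=2$,
the spectral measure of $f$ is at most $C(1+\lambda\,\E U)\dd k$. Completing the
square gives
\[
  \E[\bar Uf]-\E[\bar U(1-P)U]\le C\int_{[-\pi,\pi]^d}
  \frac{\kappa\,(1+\lambda\,\E U)}{\lambda(\kappa+\lambda)}\,\dd k
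  \le C\kappa\Big(\log\frac1\kappa+\E U\Big).
\]
Choose $\kappa=\delta/\sqrt{\log(1/\delta)}$. Then Lemma~\ref{lem:exp} yields
$\E U\le(1+o(1))\,m(\kappa)$, which is the upper bound in Theorem~\ref{th:mean}.

\subsection{Dimension at least four: the lower bound}

We force the origin to stay free and compute the cost in entropy. We need the
following property of the sequential construction, which is immediate by
induction on the cars.
\begin{itemize}
\item[(M)] Suppose that some cars are omitted and the others keep their walks.
Then each remaining car stops no later than before. At each stage the set of free
spots contains the original one, and exceeds it by the number of cars omitted so
far.
\end{itemize}
Fix a small $\eps>0$ and put $\kappa:=\delta^{1-\eps}$. In this subsection only
constants written $C_\eps$ depend on $\eps$, and $\delta$ is small in terms of
$\eps$. Choose $R$ such that $G(y)\le\eps$ for $|y|>R$. Let $b:=g/(2g(0))$ if
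$d=4$, and $b:=0$ if $d\ge5$. Set $p_y:=0$ for $|y|\le R$ and $p_y:=p-b(y)$
otherwise.

In the \emph{tilted} system the pair at $y$ is released with probability $p_y$.
Let $\tilde H$ be the indicator of its free spots. The \emph{forced} system is the
tilted one with one more rule: as soon as a car reaches the origin, the current
turn is cancelled, the previous state is restored, and the turn is recorded as
having no release. Let $H^*$ be the indicator of its free spots and $N$ the number
of cancellations. We couple both systems monotonically to the original one, with
the same walks.

\begin{lemma}\label{lem:tilt}
We have $\E\langle g,\tilde H\rangle\le C\eps\log\frac1\delta+C_\eps$.
\end{lemma}

\begin{proof}
For $d\ge5$, property (M) gives
$\E\langle g,\tilde H\rangle\le\delta/\kappa+C_\eps$. Let $d=4$ and
$\rho_*:=\delta^{-1/2+\eps/4}$. The measure $\kappa g$ is the law of the walk at a
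geometric time of mean $1/\kappa$, so all moments of $\sqrt\kappa\,|y|$ under it
are bounded. Hence $\sum_{|y|>\rho_*/2}g(y)\to0$. It remains to bound
$\sum_\rho\E Z_\rho(\tilde H)$, where $\rho$ runs over the powers of two in
$[1,\rho_*]$ and $Z_\rho(H):=\rho^{-2}\sum_{|y|\le\rho}H(y)$.

Let $\PP_\rho$ be the law under which the release probability is $p_y$ for
$|y|>\eps\rho$ and $p$ elsewhere. By (M),
\begin{equation}\label{eq:Zrho}
  \E Z_\rho(\tilde H)\le\E_\rho Z_\rho+2\rho^{-2}\sum_{|y|\le\eps\rho}(p-p_y)
  \le\E_\rho Z_\rho+C\eps^2+C_\eps\rho^{-2}.
\end{equation}
We have $b^2/(p(1-p))\le g^2$ for small $\delta$. Since
$G(y)\sim2\pi^{-2}|y|^{-2}$ and $8/\pi^2<1$,
\[
  \E\Big[\Big(\frac{\dd\PP_\rho}{\dd\PP}\Big)^2\Big]
  =\prod_{|y|>\eps\rho}\Big(1+\frac{(p-p_y)^2}{p(1-p)}\Big)
  \le C_\eps\exp\sum_{|y|>\eps\rho}g(y)^2\le C_\eps\,\frac{\rho_*}\rho .
\]
In the original system $\E Z_\rho\le C\delta\rho^2$. For $T=4\rho^2\le4/\delta$
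we have $g_T(y)\ge\rho^{-2}/C$ when $|y|\le\rho$. So~\eqref{eq:odo} gives
\[
  Z_\rho\le C\,G_TH(0)=C\big(U-P^TU-G_T\zeta-G_TM+\delta T\big)(0).
\]
By Proposition~\ref{prop:mom} and~\eqref{eq:GT} with $\alpha=\beta$ small,
$\|Z_\rho\|_3\le C_\eps\delta^{-\eps/12}$. Two applications of the
Cauchy--Schwarz inequality now give
\[
  (\E_\rho Z_\rho)^2\le C_\eps\,\frac{\rho_*}\rho\,(\E Z_\rho)^{1/2}
  (\E Z_\rho^3)^{1/2}\le C_\eps\delta^{\eps/8}.
\]
Insert this in~\eqref{eq:Zrho} and sum over the $O(\log\frac1\delta)$ values of
$\rho$.
\end{proof}

We first bound $\E N$ from below. The record of a turn is either ``no release'' or
a pair of stopped paths. Consider the turn of a site $y$ with $|y|>R$, and let
$c\le2\eps$ be the conditional probability of a cancellation, given the earlier
records. The conditional relative entropy of its record in the forced system, with
respect to the original system, is
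\[
  \operatorname{kl}(p_y-c\,\|\,p)+(p_y-c)\log\frac{p_y}{p_y-c}
  \le(2+C\eps)(b(y)+c)^2+c\le(1+C\eps)\big(2b(y)^2+c\big),
\]
where $\operatorname{kl}$ is the relative entropy of Bernoulli laws. The sites
with $|y|\le R$ contribute at most $C_\eps$. The origin stays free surely in the
forced system, and with probability $\delta$ in the original one. The total
relative entropy is therefore at least $\log\frac1\delta$, and the chain rule
gives
\begin{equation}\label{eq:Nlow}
  \log\tfrac1\delta\le(1+C\eps)\big(2|b|_2^2+\E N\big)+C_\eps .
\end{equation}

Next we bound $\E N$ from above. Off the origin $Pg=g+\kappa g$. So the path
$X_0,\dots,X_\tau$ of any car of the forced system, including the cars of
cancelled turns, satisfies
\[
  \E g(X_\tau)=g(X_0)+\kappa\,\E\sum_{j<\tau}g(X_j)
\]
conditionally on the past. Sum this over the cars. The left side becomes at least
$g(0)\E N+\E\langle g,1-H^*\rangle$. By (M) the right side is at most
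$2\sum_yp_yg(y)+\E U$. As $2p_y-1\le-2b(y)$ for all $y$,
\[
  g(0)\,\E N\le\E U-2\langle g,b\rangle+\E\langle g,H^*\rangle<\infty .
\]
By (M) again, $H^*$ exceeds $\tilde H$ at no more than $2N$ sites, and so
$\langle g,H^*-\tilde H\rangle\le2\eps N+C_\eps$. With Lemma~\ref{lem:tilt} we
obtain
\begin{equation}\label{eq:Nup}
  (g(0)-2\eps)\,\E N\le\E U-2\langle g,b\rangle+C\eps\log\tfrac1\delta+C_\eps .
\end{equation}
Combining~\eqref{eq:Nlow} and~\eqref{eq:Nup},
\[
  \E U\ge g(0)\log\tfrac1\delta+2\langle g,b\rangle-2g(0)|b|_2^2
  -C\eps\log\tfrac1\delta-C_\eps .
\]
For $d=4$ the two terms containing $b$ add up to $|g|_2^2/(2g(0))$. Thus
$\E U\ge m(\kappa)-C\eps\log\frac1\delta-C_\eps$ for every $d\ge4$. Letting
$\delta\to0$ and then $\eps\to0$ completes the proof of
Theorem~\ref{th:mean}.\qed

\appendix
\section{A maximal inequality}\label{app:max}

We prove Proposition~\ref{prop:max} by a dyadic decomposition, in the spirit of
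the maximal inequality of Peligrad and Utev~\cite{PU}. Let $\mathbf E$ denote
expectation over a simple random walk $X$ started at $0$, with $f$ fixed. Backward
induction gives the standard optimal stopping formula
\[
  S_Tf(0)=\sup_{\tau\le T}\mathbf E\sum_{i<\tau}f(X_i),
\]
where $\tau$ ranges over the stopping times of $X$.

Let $T=2^J$ and $1\le\tau\le T$. Let $\tau_j$ be the least multiple of $2^j$ which
is at least $\tau$. These are stopping times, with $\tau_0=\tau$ and $\tau_J=T$.
The difference $\tau_{j+1}-\tau_j\in\{0,2^j\}$ is determined by $\tau_j$. By the
strong Markov property,
\[
  \mathbf E\sum_{i<\tau}f(X_i)=G_Tf(0)-\sum_{j<J}\mathbf E\big[
  \mathbf 1_{\tau_{j+1}>\tau_j}G_{2^j}f(X_{\tau_j})\big]
  \le\sum_{j\le J}\mathbf E\max_{k<2^{J-j}}|G_{2^j}f(X_{k2^j})| .
\]
The right side does not depend on $\tau$. Bound each maximum by the $\ell^q$ norm
and use stationarity. Since $\gamma>1/q$,
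\begin{equation}\label{eq:ST}
  \|S_Tf\|_q\le\sum_{j\le J}2^{(J-j)/q}B2^{j\gamma}\le CBT^\gamma .
\end{equation}
Now let $T_0$ be the least power of two with $T_0^{1-\gamma}\ge B/a$, and let
$T_k:=2^kT_0$. Every bounded stopping time satisfies
$\tau\ge\sum_k\frac12T_k\mathbf 1_{\tau>T_k}$. Splitting the sum over $i<\tau$ at
the times $T_k$ and using the Markov property, we get
\[
  S(f-a)\le S_{T_0}f+\sum_{k\ge0}P^{T_k}\big(S_{T_k}f-aT_k/2\big)_+ .
\]
For $y\ge0$ and $b>0$ we have $(y-b)_+\le b\,(y/b)^{q/r}$. So by~\eqref{eq:ST} the
$k$-th summand has $L^r$ norm at most
\[
  CaT_k\,(BT_k^{\gamma-1}/a)^{q/r}\le CaT_0\,2^{k(1-(1-\gamma)q/r)} .
\]
This is summable because $\gamma<1-r/q$. Also $BT_0^\gamma\le aT_0$. Hence
$\|S(f-a)\|_r\le CaT_0\le Ca(B/a)^{1/(1-\gamma)}$.\qed

\section{Ground state processes}\label{app:gs}

Let $V$ be continuous with $V(y)\ge|y|-C$, and let
$\mathsf H:=-\frac1{8\pi}\partial_y^2+4\pi V$ on $L^2(\R)$. Let
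$\mathbb W^t_{y,y'}$ be the unnormalized bridge measure, from $y$ to $y'$ in time
$t$, of Brownian motion with variance $1/(4\pi)$ per unit time. The following
facts are standard~\cite{Simon}. The operator $e^{-t\mathsf H}$ is trace class,
with kernel
\begin{equation}\label{eq:FK}
  e^{-t\mathsf H}(y,y')=\int e^{-4\pi\int_0^tV(b_s)\dd s}\,
  \mathbb W^t_{y,y'}(\dd b).
\end{equation}
The lowest eigenvalue $E$ of $\mathsf H$ is simple, with a positive normalized
eigenfunction $\Omega$. The \emph{ground state process} $\mathcal X$ is defined by
\begin{equation}\label{eq:gs}
  \E\prod_{i=1}^jf_i(\mathcal X(t_i))=\big(\Omega,\,f_1e^{-(t_2-t_1)(\mathsf H-E)}
  f_2\cdots e^{-(t_j-t_{j-1})(\mathsf H-E)}f_j\,\Omega\big)_{L^2}
\end{equation}
for $t_1<\dots<t_j$ and bounded continuous $f_i$. The same applies on the
half-line with Dirichlet condition. In particular $\mathcal A$ is the ground state
process of $\mathsf A:=-\partial_y^2+y$ on $(0,\infty)$.

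\begin{lemma}\label{lem:chain}
Let $(b_t)_{t\in h\Z/T\Z}$ have density proportional to
$\exp(-4\pi h\sum_t[(b_{t+h}-b_t)^2/(2h^2)+V(b_t)])$. As $h\to0$ and then
$T\to\infty$, its finite dimensional distributions converge to those of
$\mathcal X$.
\end{lemma}

\begin{proof}
The chain is the restriction to $h\Z/T\Z$ of a loop with law proportional to
$\exp(-4\pi h\sum_tV(b_t))\,\mathbb W^T_{y,y}(\dd b)\,\dd y$. The weight is at most
$C_T\exp(-4\pi T\min|b|)$, which is integrable because
$\min|b|\ge|y|-\max|b-y|$. By dominated convergence and~\eqref{eq:FK}, as $h\to0$
the expectation of $\prod_if_i(b_{t_i})$ tends to
\[
  \operatorname{Tr}\big(f_1e^{-(t_2-t_1)\mathsf H}f_2\cdots f_j
  e^{-(T-t_j+t_1)\mathsf H}\big)\big/\operatorname{Tr}e^{-T\mathsf H}.
\]
This tends to~\eqref{eq:gs}, since $e^{-T(\mathsf H-E)}$ converges in trace norm
to the projection on $\Omega$.
\end{proof}

\begin{lemma}\label{lem:wall}
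As $\eps\to0$ the ground state process for $V=V_\eps$ converges, in finite
dimensional distributions, to that of $-\frac1{8\pi}\partial_y^2+4\pi y$ on
$(0,\infty)$ with Dirichlet condition.
\end{lemma}

\begin{proof}
The weight in~\eqref{eq:FK} tends to $\mathbf 1_{\{b\ge0\}}e^{-4\pi\int_0^tb}$,
which gives the Dirichlet kernel extended by zero. By~\eqref{eq:V} it is dominated
by the weight for the potential $|y|-C$, whose kernel is square integrable. So for
each $t>0$ the operators converge in Hilbert--Schmidt norm. The top eigenvalue of
the limit is simple. Hence $E$ and $\Omega$ converge, and so does~\eqref{eq:gs}.
\end{proof}

Finally, $\mathsf A$ has eigenvalues $\omega_j$ and normalized eigenfunctions
$\Omega_j(y)=\Ai(y-\omega_j)/\Ai'(-\omega_j)$. We use the classical formulas
\begin{equation}\label{eq:airy}
  (\Omega_1,y\,\Omega_1)=\tfrac23\omega_1,\qquad
  (\Omega_j,y\,\Omega_1)=-2(\omega_j-\omega_1)^{-2}\quad(j\ge2).
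\end{equation}
The first follows by differentiating the lowest eigenvalue $c^{2/3}\omega_1$ of
$-\partial_y^2+cy$ at $c=1$. For the second, integration by parts gives
$(\omega_j-\omega_1)(\Omega_j,y\Omega_1)=-2(\Omega_j,\Omega_1')$ and
$(\omega_j-\omega_1)(\Omega_j,\Omega_1')=\Omega_j'(0)\Omega_1'(0)=1$.

\begin{thebibliography}{99}
\bibitem{ADG} S.~Albeverio, F.~C.~De Vecchi and M.~Gubinelli. Elliptic stochastic
quantization. \emph{Ann. Probab.} 48, 2020. arXiv:1812.04422.
\bibitem{ADG2} S.~Albeverio, F.~C.~De Vecchi and M.~Gubinelli. The elliptic
stochastic quantization of some two dimensional Euclidean QFTs. arXiv:1906.11187.
\bibitem{BD} N.~Barashkov and F.~C.~De Vecchi. Elliptic stochastic quantization of
Sinh-Gordon QFT. arXiv:2108.12664.
\bibitem{BP} A.~Bou-Rabee and C.~Panagiotis. Preprint on the critical scaling of
parking, 2026. Quoted from memory.
\bibitem{BPS} A.~Bou-Rabee, Y.~Peres and E.~Sava-Huss. Preprint on divisible
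sandpiles and random walks in random scenery, 2026. Quoted from memory.
\bibitem{BI} D.~Brydges and J.~Imbrie. Branched polymers and dimensional
reduction. \emph{Ann. of Math.} 158, 2003.
\bibitem{CRS} M.~Cabezas, L.~T.~Rolla and V.~Sidoravicius. Non-equilibrium phase
transitions: activated random walks at criticality. \emph{J. Stat. Phys.} 155,
2014.
\bibitem{CHR} A.~Cipriani, R.~S.~Hazra and W.~M.~Ruszel. Scaling limit of the
odometer in divisible sandpiles. \emph{Probab. Theory Related Fields} 172, 2018.
\bibitem{DGJLS} M.~Damron, J.~Gravner, M.~Junge, H.~Lyu and D.~Sivakoff. Parking
on transitive unimodular graphs. \emph{Ann. Appl. Probab.} 29, 2019.
\bibitem{DLS} M.~Damron, H.~Lyu and D.~Sivakoff. Stretched exponential decay for
subcritical parking times on $\Z^d$. \emph{Random Structures Algorithms} 59, 2021.
\bibitem{DF} P.~Diaconis and W.~Fulton. A growth model, a game, an algebra,
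Lagrange inversion, and characteristic classes. \emph{Rend. Sem. Mat. Univ.
Politec. Torino} 49, 1991.
\bibitem{FS} P.~L.~Ferrari and H.~Spohn. Constrained Brownian motion: fluctuations
away from circular and parabolic barriers. \emph{Ann. Probab.} 33, 2005.
\bibitem{JLS} D.~Jerison, L.~Levine and S.~Sheffield. Logarithmic fluctuations for
internal DLA. \emph{J. Amer. Math. Soc.} 25, 2012.
\bibitem{JJLS} T.~Johnson, M.~Junge, H.~Lyu and D.~Sivakoff. Particle density in
diffusion-limited annihilating systems. \emph{Ann. Probab.} 51, 2023.
\bibitem{KLP} A.~Klein, L.~J.~Landau and J.~F.~Perez. Supersymmetry and the
Parisi--Sourlas dimensional reduction: a rigorous proof. \emph{Comm. Math. Phys.}
94, 1984.
\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random walk: a modern introduction}.
Cambridge University Press, 2010.
\bibitem{LMPU} L.~Levine, M.~Murugan, Y.~Peres and B.~E.~Ugurcan. The divisible
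sandpile at critical density. \emph{Ann. Henri Poincar\'e} 17, 2016.
\bibitem{LP} L.~Levine and Y.~Peres. Strong spherical asymptotics for rotor-router
aggregation and the divisible sandpile. \emph{Potential Anal.} 30, 2009.
\bibitem{NT} D.~Nualart and S.~Tindel. Quasilinear stochastic elliptic equations
with reflection. \emph{Stochastic Process. Appl.} 57, 1995.
\bibitem{PS} G.~Parisi and N.~Sourlas. Random magnetic fields, supersymmetry, and
negative dimensions. \emph{Phys. Rev. Lett.} 43, 1979.
\bibitem{PU} M.~Peligrad and S.~Utev. A new maximal inequality and invariance
principle for stationary sequences. \emph{Ann. Probab.} 33, 2005.
\bibitem{PRS} M.~Przykucki, A.~Roberts and A.~Scott. Parking on the integers.
\emph{Ann. Appl. Probab.} 33, 2023.
\bibitem{Simon} B.~Simon. \emph{Functional integration and quantum physics}.
Academic Press, 1979.
\bibitem{Varin} Z.~Varin. The golf model on $\Z/n\Z$ and on $\Z$. Preprint, 2024.
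\end{thebibliography}
\end{document}
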